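\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The one-phase problem with general Dirichlet data]{Boundary regularity in the one-phase problem with general Dirichlet data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe minimizers of the one-phase Bernoulli problem near the fixed boundary for an arbitrary nonnegative $C^{1,1}$ datum $g$. In every dimension we obtain the optimal rate at which the free boundary separates, and we show that the separation is governed by a thin one-phase problem with weight $4g$. In dimensions two and three we classify all boundary blowups. The only curved one is Wagner's jet root, and because of it $C^1$ regularity can fail even for analytic data.
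\end{abstract}

\maketitle

\section{Introduction}

Let $\W\subset\R^n$, $n\ge2$, be a bounded $C^{1,1}$ domain with inner normal $\nu$. Let $Q>0$ be Lipschitz on $\bar\W$ and let $g\in C^{1,1}(\p\W)$ be nonnegative. We consider a minimizer $u\geq0$ of
\[
J(u)=\int_\W |Du|^2+Q^2\chi_{\{u>0\}}\,dx,\qquad u=g\text{ on }\p\W.
\]
It is harmonic in $\W^+=\{u>0\}\cap\W$ and satisfies $|Du|=Q$ on the free boundary $F=\p\W^+\cap\W$.

The free boundary can reach $\p\W$ only at zeros of $g$. Where $g$ vanishes on an open piece of $\p\W$, Chang-Lara and Savin \cite{CS} proved that $F$ joins the fixed boundary in a $C^{1,1/2}$ way. This leaves out the points of $\p\{g>0\}$. There the approach is known to be tangential \cite{KKS}, but to our knowledge neither its rate nor the shape of $F$ has been determined. We answer these questions with no assumption on the zero set of $g$.

For a small $t_0>0$ we define the \emph{contact set}
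\[
\Lambda=\{x_0\in\p\W:\ u(x_0+t\nu(x_0))>0\text{ for }0<t<t_0\},
\]
and we write $\p'\Lambda$ for its boundary relative to $\p\W$. The first result is the optimal estimate at the points where the positive phase separates from $\p\W$.

\begin{theorem}\label{thm:main}
There are $t_0,C>0$, depending only on $\W,g,Q$, with the following properties. Let $x_0\in\p\W$, $\nu=\nu(x_0)$, $x\in\W$ and $r=|x-x_0|$.
\begin{itemize}
\item[(i)] If $x_0\in\p'\Lambda$, then
\[
|u(x)-Q(x_0)\,\nu\cdot(x-x_0)|\le C\big(g(x_0)+\sqrt{g(x_0)\,r}+r^{3/2}\big).
\]
\item[(ii)] If $x_0\in\Lambda$ and $g(x_0)=0$, then for some $\gamma\ge Q(x_0)$,
\[
|u(x)-\gamma\,\nu\cdot(x-x_0)|\le Cr^{3/2}.
\]
In particular $\dist(x,\p\W)\le C|x-x_0|^{3/2}$ for all $x\in F$.
\item[(iii)] If $x_0\notin\Lambda$ and $g(x_0)=0$, then near $x_0$ the set $\W^+$ is a film along $\p\W$ of thickness at most $Cg$.
\end{itemize}
\end{theorem}

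The exponent $3/2$ is optimal already when $g$ vanishes near $x_0$, see \cite{CS,DSV}. The term $\sqrt{g(x_0)r}$ is optimal by Theorems \ref{thm:fold} and \ref{thm:ex} below.

A formal computation explains the role of $g$. Take $\W=\{x_n>0\}$ and $Q\equiv1$. Up to a term fixed by the boundary values, $J$ equals
\begin{equation}\label{eq:E}
E(u)=\int_{\{u>0\}}|Du-e_n|^2 .
\end{equation}
Suppose that $u\approx(x_n-\e\omega)_+$. Wherever $\omega(x',0)>0$, the main part of $\W^+$ has left the fixed boundary. The boundary condition then forces a film $u\approx(g-x_n)_+$ to stay behind, at a cost of $4g$ per unit area. The main part costs $\e^2\int|D\omega|^2$. Thus a datum of size $\e^2$, although much smaller than the flatness $\e$, enters the limit problem at leading order.

To state this precisely, write locally $\W=\{x_n>\psi(x')\}$ and $g=g(x')$, and consider the conditions
\begin{gather}
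\|\psi\|_{C^{1,1}}+\|g\|_{C^{1,1}}+\|Q-1\|_{C^{0,1}}\le\e^2,\tag{$C_\e$}\\
|u-x_n|\le\e\quad\text{in }\W.\tag{$F_\e$}
\end{gather}
We set $B_r^+=B_r\cap\{x_n>0\}$ and $B_r'=B_r\cap\{x_n=0\}$.

\begin{theorem}\label{thm:thin}
Let $u_j$ be minimizers satisfying $(C_{\e_j})$ and $(F_{\e_j})$ in $B_4$, with $\e_j\to0$. Along a subsequence, $g_j/\e_j^2\to\bar g$ and $u_j=(x_n-\e_j\omega)_++o(\e_j)$ uniformly in $\W_j\cap B_1$. The function $\omega$ is $C^{1/2}$ and is a local minimizer of
\[
\cJ(\omega)=\int_{B_1^+}|D\omega|^2\,dx+4\int_{B_1'}\bar g\,\chi_{\{\omega>0\}}\,dx'
\]
among functions that are nonnegative on $B_1'$. Moreover, if $S\subset B_1'\cap\{\bar g>0\}$ is compact and $j$ is large, then:
\begin{itemize}
\item[(a)] if $\omega>0$ on $S$, the free boundary over $S$ consists of exactly two $C^1$ graphs, at distances $(1+o(1))\e_j\omega$ and $(1+o(1))g_j$ from $\p\W_j$;
\item[(b)] if $\omega=0$ near $S$ in $B_1'$, there is no free boundary over $S$.
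\end{itemize}
\end{theorem}

For $\bar g=0$ this is the Signorini problem found in \cite{CS}. For constant $\bar g>0$ it is the \emph{thin one-phase problem} of Caffarelli, Roquejoffre and Sire \cite{CRS}. By Theorem \ref{thm:main}, the hypotheses hold around $x_0\in\p'\Lambda$ at every scale $g(x_0)\ll r\ll1$, with $\e^2=C(r+g(x_0)/r)$. One sees the Signorini problem for $r\gg\sqrt{g(x_0)}$ and the thin one-phase problem for $r\ll\sqrt{g(x_0)}$.

At the scale $r\sim g(x_0)$ the two graphs meet. The model for this is the planar solution $u_W$ given by
\begin{equation}\label{eq:W}
x_1+ix_n=\frac2\pi\Big(\zeta+2e^\zeta+\frac{e^{2\zeta}}2\Big),\qquad
u_W=1+\frac2\pi\im\Big(\frac{e^{2\zeta}}2-\zeta\Big),\qquad 0\le\im\zeta\le\frac\pi2,
\end{equation}
and extended by zero to the rest of the half plane. Its free boundary is a single folded curve. As $x_1\to-\infty$, one branch tends to $x_n=1$ and the other grows like $4\sqrt{|x_1|/\pi}$. In hydrodynamics, \eqref{eq:W} is Wagner's flow at the root of the spray jet of a planing plate \cite{Wa,HOW}.

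For $x_0\in\p\W$ we write $u_{x_0,r}(x)=u(x_0+rOx)/(rQ(x_0))$, where $O$ is orthogonal and $Oe_n=\nu(x_0)$.

\begin{theorem}\label{thm:fold}
Let $n\le3$. Up to isometries of $\R^n_+$, the only possible Lipschitz local minimizers in $\R^n_+$ with $Q\equiv1$ and $g\equiv1$ are
\[
1+\gamma x_n\quad(\gamma\ge1),\qquad (1-x_n)_+,\qquad u_W.
\]
Consequently, the following hold along subsequences and up to isometries.
\begin{itemize}
\item[(a)] If $x_j+r_j\nu(x_j)\in F$ with $x_j\in\p\W$ and $r_j\to0$, then $u_{x_j,r_j}$ converges to $(x_n-1)_+$, to $(1-x_n)_+$, or to a dilation of $u_W$.
\item[(b)] If $x_j\in\p'\Lambda$ and $0<r_j=g(x_j)/Q(x_j)\to0$, then $u_{x_j,r_j}\to u_W$.
\end{itemize}
In both cases the free boundaries converge locally in $C^1$ inside $\R^n_+$.
\end{theorem}

Folds do occur, so the pointwise estimate (ii) cannot be upgraded to $C^1$ regularity of $F$.

\begin{theorem}\label{thm:ex}
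Let $\W=B_1\subset\R^3$ and $Q\equiv1$. There is a real analytic $g\ge0$ such that every minimizer has points $x_j\in\p'\Lambda$ with $0<g(x_j)\to0$. At any limit point of the $x_j$, the tangent planes of $F$ have no limit and $\W^+$ is not a Lipschitz domain.
\end{theorem}

We do not classify the folds for $n\ge4$. In particular, we leave open whether singular points of $F$ can accumulate at $\p\W$ in high dimensions.

\subsection{Earlier work and outline}

The interior theory goes back to Alt and Caffarelli \cite{AC}; see also \cite{V}. Singularities were excluded for $n=3$ in \cite{CJK}, for $n=4$ in \cite{JS}, and recently for $n\le6$ in \cite{O}. We use only the case $n\le3$.

Gurevich \cite{G} studied Lipschitz bounds up to a Dirichlet boundary, and Fern\'andez-Real and Gruen \cite{FG} proved continuity for rough data. Karakhanyan, Kenig and Shahgholian \cite{KKS} showed, also for two phases, that $F$ is tangent to $\p\W$ where the datum vanishes with its gradient. Their modulus comes from compactness and is not explicit; see \cite{MS} for variable coefficients. Data with a kink lead to a positive contact angle \cite{KS}. For data that vanish locally, the theorem of \cite{CS} has been complemented by results on the size of $\p'\Lambda$ in analytic domains \cite{DSV,FSV}. In the plane, the formal matching of the jet root with a square root singularity is classical \cite{Wa,HOW}. Theorem \ref{thm:thin} is a rigorous variational counterpart of it in any dimension.

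Section \ref{sec:prelim} contains barriers and known results. In Section \ref{sec:thin} we prove Theorem \ref{thm:thin}, together with a gradient estimate that provides the compactness. Section \ref{sec:opt} proves Theorem \ref{thm:main}. The difficulty there is that a weight $g\sim|x|^2$ has exactly the scaling of the $3/2$-homogeneous Signorini solution. Treating it as an error in a monotonicity formula would lose a logarithm. We show instead that its effect has a favorable sign, by combining the Weiss energy of \cite{GP} with a three-scale inequality in the spirit of \cite{S}. Section \ref{sec:fold} proves Theorems \ref{thm:fold} and \ref{thm:ex}. The reduction to the plane uses the Liouville argument of \cite{BCN,AmC}.

\section{Preliminaries}\label{sec:prelim}

In local coordinates we write $d=x_n-\psi(x')$. Since $g\ge0$ is $C^{1,1}$, we have $|Dg|^2\le Cg$. Hence $u_{x_0,r}$ satisfies $(C_\e)$ in $B_R$, for $r$ small, with
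\begin{equation}\label{eq:scale}
\e^2=C_R\big(r+g(x_0)/r\big).
\end{equation}
A \emph{global minimizer} is a Lipschitz local minimizer in $\R^n_+$ with $Q\equiv1$ and constant datum.

\subsection{Interior results}

We use the following facts from \cite{AC,V}. A minimizer is subharmonic and satisfies the free boundary condition in the viscosity sense. Let $B_r(x)\subset\W$. If $u(x)=0$, then $|Du|\le C$ in $B_{r/2}(x)$. If $x\in\overline{\W^+}$, then $\sup_{B_r(x)}u\ge cr$ (nondegeneracy). Limits of uniformly Lipschitz minimizers with converging data are minimizers. By \cite{FG}, $u$ is continuous up to $\p\W$. We also need the flatness theorem.

\begin{theorem}[\cite{D}]\label{thm:flat}
Let $u$ be a viscosity solution in $B_1$ with $\|Q-1\|_{C^{0,1}}\le\e^2$ and $(x_n-\e)_+\le u\le(x_n+\e)_+$. If $\e$ is small, then $F\cap B_{1/2}$ is a $C^{1,1/2}$ graph and
\[
\|u-x_n\|_{C^{1,1/2}(\overline{\W^+}\cap B_{1/2})}\le C\e .
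\]
\end{theorem}

\subsection{Barriers and Lipschitz bounds}

Let $G\subset\W$ be open and bounded, and let $V\in C^{1,1}_{loc}(G)\cap C(\bar G)$. The viscosity property gives two comparison principles.
\begin{itemize}
\item If $\Delta V>0$ and $|DV|>Q$ in $G$, then the minimum of $u-V$ over $\bar G$ is attained on $\p G$.
\item If $\Delta V<0$ and $0<|DV|<Q$ in $G$, then the maximum of $u-V$ over $\overline{G\cap\W^+}$ is attained on $\p G$.
\end{itemize}

\begin{lemma}\label{lem:bar}
Given $\delta\in(0,1/2]$ there is $\eta>0$ such that a minimizer in $\W\cap B_1$ has the following properties in $\W\cap B_{1/2}$.
\begin{itemize}
\item[(a)] If $(C_\e)$ holds with $\e^2\le\eta$, then $u\ge g-(1+\delta)d$.
\item[(b)] If in addition $u\le\eta$ in $\W\cap B_1$, then $u\le(g-(1-\delta)d)_+$.
\item[(c)] Let $0<\mu\le1$ and let $g\ge0$ be arbitrary. If $\|\psi\|_{C^{1,1}}+\|Q-1\|_{L^\infty}\le\eta\mu$ and $u\ge(1+\mu)x_n-\eta\mu$ in $\W\cap B_1$, then $u\ge d$.
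\end{itemize}
\end{lemma}

\begin{proof}
Fix $y'\in B'_{1/2}$ and set
\[
G=\{|x'-y'|<1/8,\ 0<d<1/(8n)\},\qquad q=|x'-y'|^2-nd^2.
\]
In $G$ we have $\Delta q\le-1$ and $|Dq|\le1$. Also $q\ge0$ on the bottom of $G$, $q\ge1/128$ on its side, and $q\le0$ on its axis. We compare $u$ with, respectively,
\[
g-(1+\delta)d-\sqrt\eta\,q,\qquad g-(1-\delta)d+\sqrt\eta\,q,\qquad (1+\mu/2)d-\mu q/4 .
\]
For small $\eta$ these functions satisfy the required differential inequalities and are correctly ordered with $u$ on the bottom. The first is negative on the side and on the top. The third is below $(1+\mu)x_n-\eta\mu$ there. In case (b), nondegeneracy gives $d\le C\eta$ in $\W^+\cap B_{3/4}$. So $\overline{\W^+}$ misses the top, and the second function exceeds $\eta$ where $\overline{\W^+}$ meets the side. The conclusions follow on the axis of $G$. For $d\ge1/(8n)$ they are immediate.
\end{proof}

A bound $|u-g|\le Cd$ implies a gradient bound, since in $B_{d/8}(x)$ the function $u$ either is harmonic or has a zero. Under $(C_\e)$ and $(F_\e)$ in $B_4$, the function $u-g-d$ vanishes on $\p\W$, is at most $C\e$, and has Laplacian at least $-C\e^2$. Together with Lemma \ref{lem:bar}(a) this gives, for small $\e$,
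\begin{equation}\label{eq:lip}
u\le g+(1+C\e)d,\qquad |Du|\le C\qquad\text{in }\W\cap B_{7/2}.
\end{equation}
In the setting of the introduction, let $h$ be the harmonic extension of $g$ and let $\Delta\phi=-1$ in $\W$ with $\phi=0$ on $\p\W$. Comparison in a collar of $\p\W$ gives $h-C\phi\le u\le h$. So $u$ is Lipschitz in $\W$, with a constant depending only on $\W,g,Q$.

\subsection{Global solutions}

\begin{lemma}\label{lem:zero}
A global minimizer with datum $0$ is one of $0$, $\gamma x_n$ with $\gamma\ge1$, or $(x_n-L)_+$ with $L>0$.
\end{lemma}

\begin{proof}
Let $v\not\equiv0$ and $\gamma=\sup v/x_n$. The function $\gamma x_n-v$ is nonnegative and superharmonic. If one of its blowdowns were nonzero, the Hopf barrier would give $\gamma x_n-v\ge cx_n$, against the choice of $\gamma$. So $v$ blows down to $\gamma x_n$, and $\gamma\ge1$ by \cite[Section 2]{CS}.

If $\gamma>1$, Lemma \ref{lem:bar}(c) shows that $v$ is positive. It is then harmonic, so $v=\gamma x_n$. Let $\gamma=1$. The $C^{1,\beta}$ estimate for flat solutions \cite[Section 3]{CS}, or Theorem \ref{thm:flat} if $\overline{\{v>0\}}$ misses the fixed boundary, gives $[Dv]_{C^\beta(\{v>0\}\cap B_R)}\le CR^{-\beta}$ for large $R$. Thus $Dv=e_n$ in $\{v>0\}$.
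\end{proof}

Suppose a Lipschitz function $f\ge0$ of one variable has $f(0)\ge g>0$ and first vanishes at $\ell$. Then
\begin{equation}\label{eq:col}
\int_0^\ell(f'-1)^2\ge\frac{(g+\ell)^2}\ell\ge4g .
\end{equation}

\begin{lemma}\label{lem:nodet}
No global minimizer $v$ with datum $1$ equals $x_n-L$ on $\{x_n\ge L\}$ for some $L>0$.
\end{lemma}

\begin{proof}
Otherwise $x_n-L\le v\le x_n+1$ by the maximum principle. The competitor
\[
\tilde v=\max\big\{v,\ x_n+1-(L+1)R^{-1/2}(|x|-R)_+\big\}
\]
equals $x_n+1$ in $B_R^+$ and equals $v$ outside $B_{R+\sqrt R}$. In the latter ball $E(\tilde v)\le CR^{n-3/2}$, while $E(v)\ge cR^{n-1}$ by \eqref{eq:col}.
\end{proof}

For a unit vector $\xi\in\R^{n-1}$ let $U_\xi=\re(x'\cdot\xi+i|x_n|)^{3/2}$. We recall from \cite{ACS} that solutions of the Signorini problem are locally Lipschitz, with estimates, and that their even extensions are superharmonic. Their frequency is monotone and is at least $3/2$ at free boundary points. The homogeneous solutions of degree in $(1,2)$ are the multiples of the $U_\xi$. So a solution in $\R^n_+$ that is $O(|x|^{7/4})$ at infinity is homogeneous about each of its free boundary points, and is affine if it has none. It is therefore one of
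\begin{equation}\label{eq:sig}
a,\qquad -ax_n,\qquad aU_\xi(x'-y',x_n),\qquad\text{with }a\ge0.
\end{equation}

\section{The thin one-phase limit}\label{sec:thin}

The compactness in Theorem \ref{thm:thin} will come from the estimate
\begin{equation}
|Du-e_n|\le \e/\sqrt d\quad\text{in }\W^+.\tag{$G_\e$}
\end{equation}
We first derive its consequences. We then use them, in a blowup argument, to prove the estimate itself. Let $\mathcal C=\{|x'|<1,\ |x_n|<1\}$.

\begin{lemma}\label{lem:w}
Assume that $(C_\e)$, $(G_\e)$, $|Du|\le C$ and $|u-x_n|\le1/10$ hold in $\W\cap\mathcal C$, with $\e$ small. There is a function $w$ on $\mathcal C$, with $[w]_{C^{1/2}}\le C\e$ and $w(x',0)\ge-C\e^2$, such that:
\begin{itemize}
\item[(a)] $|u-(x_n-w)_+|\le C\e^2$, and $u=x_n-w$ where $u\ge C\e^2$;
\item[(b)] $|u-(x_n-w)|\le C\e^2$ in $\W^+\cap\{x_n\ge5\e^2\}$;
\item[(c)] if $w(x',0)\ge C\e^2$, then $u(x',x_n)=0$ for $5\e^2\le x_n\le6\e^2$;
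\item[(d)] if $w(\cdot,0)\ge C\e^2$ on $B'_\rho(y')\subset B_1'$, with $C\e^2\le\rho\le1/2$, and $y$ is the highest point of $F$ over $y'$, then in $\W^+\cap B_{\rho/2}(y)\cap\{x_n>5\e^2\}$,
\[
|Du-e_n|\le C\e\rho^{-1/2},\qquad |1-\p_nu|\le C\e\rho^{-1}\big(\e+|x-y|^{1/2}\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
In $\W^+\cap\{x_n\ge5\e^2\}$ we have $|Du-e_n|\le1/2$. Choose $s=C\e^2$ so that $u<s$ where $x_n\le5\e^2$. Then $\{u\ge s\}$ is the epigraph of a $1$-Lipschitz function $k(x')$, and $u=0$ for $5\e^2\le x_n\le k(x')-2s$. Set $w=x_n-u$ on the epigraph and $w=k(x')-s$ below it.

Two points $x,\bar x$ of the epigraph can be joined by a path that rises by $2|x-\bar x|$ (or to the top of $\mathcal C$), moves horizontally, and descends. Integrating $(G_\e)$ along this path gives the H\"older bound. Properties (a), (b), (c) follow from the construction.

In (d), the function $u\chi_{\{x_n>5\e^2\}}$ is a viscosity solution in $B_\rho(y)$ by (c). By (a) and (b) it lies between $(x_n-y_n\pm C\e\sqrt\rho)_+$. Theorem \ref{thm:flat} gives the first bound and $[Du]_{C^{1/2}}\le C\e/\rho$. The second bound follows because $2(1-\p_nu)=|Du-e_n|^2+1-Q^2$ at $y$.
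\end{proof}

\begin{lemma}\label{lem:gamma}
Let $u_j$ satisfy the hypotheses of Lemma \ref{lem:w} with $\e_j\to0$. Suppose that $w_j/\e_j\to\omega$ and $g_j/\e_j^2\to\bar g$ uniformly. Then $\omega\ge0$ on $B_1'$, and $\omega$ is a local minimizer of $\cJ$ under this constraint.
\end{lemma}

\begin{proof}
The sign condition follows from Lemma \ref{lem:w}. We fix $R<1$, compute all energies in $B_R$, and drop the index $j$. For $v\ge0$,
\[
J(v)=E(v)+\int(2\p_nv+Q^2-1)-\int_{\{v=0\}}(Q^2-1).
\]
Hence $E(u)\le E(v)+o(\e^2)$ for competitors whose zero sets have measure $o(1)$.

Given a Lipschitz function $\varphi$, let
\[
V=\max\{g+d-\e\varphi(x',d),\ g-d,\ 0\}.
\]
Where $V$ equals the first entry, $|DV-e_n|\le\e|D\varphi|+C\e^2$. The second entry is strictly the largest only if $d<g$ and $\varphi(x',0)>0$, and there $|DV-e_n|^2\le4+C\e^2$. Therefore
\begin{equation}\label{eq:limsup}
\limsup\e^{-2}E(V)\le\cJ(\varphi).
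\end{equation}
We claim that
\begin{align}
\cJ(\min\{\omega,\varphi\})&\le\cJ(\varphi)&&\text{if }\varphi<\omega\text{ on }\p B_R\cap\{x_n\ge0\},\label{eq:min}\\
\cJ(\max\{\omega,\varphi\})&\le\cJ(\varphi)&&\text{if }\varphi>\omega\text{ on }\p B_R\cap\{x_n\ge0\}\text{ and }\varphi\ge0\text{ on }B_R'.\label{eq:max}
\end{align}

For \eqref{eq:min}, replace $V$ by $\max\{V,u-(R-|x|)\}$. By Lemma \ref{lem:w}(b), this changes $V$ only within distance $C\e^2$ of $\p B_R'$. That set has volume $O(\e^4)$, so \eqref{eq:limsup} still holds. Now $\min\{u,V\}$ is a competitor for $u$. Since
\[
E(\min\{u,V\})+E(\max\{u,V\})=E(u)+E(V),
\]
we obtain $E(\max\{u,V\})\le E(V)+o(\e^2)$.

We bound the left side from below. On $\{x_n>\delta\}$, for any fixed $\delta>0$, the functions $(x_n-\max\{u,V\})/\e$ converge to $\min\{\omega,\varphi\}$, and the Dirichlet integral is lower semicontinuous. If both $\omega$ and $\varphi$ are positive at $(x',0)$, then $u$ and $V$ eventually vanish at $(x',5\e^2)$. By \eqref{eq:col}, the vertical segment below this point contributes at least $4g(x')$. Fatou's lemma gives \eqref{eq:min}.

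For \eqref{eq:max}, note that $V=g$ on $\p\W$. Replace $V$ by $\min\{V,u+R-|x|\}$, which by Lemma \ref{lem:w}(a) is again a change on a set of volume $O(\e^4)$. Using $\max\{u,V\}$ as a competitor gives $E(\min\{u,V\})\le E(V)+o(\e^2)$. The same lower bound concludes.

Taking $\varphi$ large on a smaller ball in \eqref{eq:min} shows that $\omega\in H^1_{loc}$. Now let $v\in H^1(B_R^+)$ be nonnegative on $B_R'$ and equal to $\omega$ near $\p B_R$. Mollify $v_+$ after even reflection. Mollify $v_-$ after extension by zero and an upward shift. Compose the difference with
\begin{equation}\label{eq:T}
T_\tau(t)=\operatorname{sign}(t)(|t|-\tau)_+,
\end{equation}
letting $\tau\to0$ slowly. This produces Lipschitz functions $\varphi_k$, nonnegative on $B_R'$, with $\limsup\cJ(\varphi_k)\le\cJ(v)$. They converge to $v$ in $H^1$, and uniformly near $\p B_R$.

Apply \eqref{eq:min} and \eqref{eq:max} to $\varphi_k\mp t_k\phi$. Here $\phi\ge0$ equals $1$ on $\p B_R$ and is supported in a thin shell, and $t_k\to0$ slowly. Letting $k\to\infty$ and then shrinking the shell, we find that $\cJ(\min\{\omega,v\})$ and $\cJ(\max\{\omega,v\})$ are both at most $\cJ(v)$. Their sum is $\cJ(\omega)+\cJ(v)$, so $\cJ(\omega)\le\cJ(v)$.
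\end{proof}

\begin{proposition}\label{prop:grad}
If $(C_\e)$ and $(F_\e)$ hold in $B_4$ and $\e$ is small, then $(G_{C\e})$ holds in $B_2$, with $C=C(n)$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence with $\e\to0$ and
\[
\Theta:=\sup_{\W^+\cap B_3}(3-|x|)\sqrt d\,|Du-e_n|\gg\e .
\]
Choose $p\in\W^+$ where at least half of $\Theta$ is attained. Set $\rho=3-|p|$, $\ell=d(p)$ and $\delta=|Du(p)-e_n|$. By \eqref{eq:lip} and the estimates for harmonic functions, $\delta\le C\min\{1,\e/\ell\}$. Since $\rho\sqrt\ell\,\delta\gg\e$, we get $\ell\ll\rho^2$ and $\e^2/\ell\ll\delta^2$.

Rescale $u$ by the factor $\ell$ around the point of $\p\W$ below $p$, and call the result $v$. On every fixed ball, $v$ eventually satisfies $(G_{4\delta})$ and $(C_{o(\delta)})$. Moreover $v(e_n)>0$ and $|Dv(e_n)-e_n|=\delta$. By Lemma \ref{lem:zero}, nondegeneracy and $(G_{4\delta})$, a subsequence converges to $(x_n-L)_+$ with $0\le L\le1$. Theorem \ref{thm:flat}, or harmonicity if $L<1$, then shows that $\delta\to0$.

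Fix a large $R$. The function $\tilde v(x)=v(Rx)/R$ satisfies the hypotheses of Lemma \ref{lem:w} with $\tilde\e=4\delta/\sqrt R$, and
\begin{equation}\label{eq:big}
|D\tilde v(e_n/R)-e_n|=\tilde\e\sqrt R/4 .
\end{equation}
Let $w$ be the associated function. If $w(0)\ge C_1\tilde\e$ with $C_1(n)$ large, then Lemma \ref{lem:w}(d) applies on $B'_{1/2}$ and bounds the left side of \eqref{eq:big} by $C\tilde\e$. If not, then $|w|\le C\tilde\e$. By Lemma \ref{lem:gamma} with $\bar g=0$, $w/\tilde\e$ subconverges to a solution of the Signorini problem, smoothly near $e_n/R$. The Lipschitz estimate for that solution again gives the bound $C\tilde\e$. In both cases $C$ is independent of $R$, which contradicts \eqref{eq:big} for $R$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
The convergence and the minimality follow from Proposition \ref{prop:grad} and Lemmas \ref{lem:w} and \ref{lem:gamma}. The constant in $C\e_j$ is harmless, because minimality is preserved by $(\omega,\bar g)\mapsto(\lambda\omega,\lambda^2\bar g)$.

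In (a), the upper graph is given by Lemma \ref{lem:w}(d). Below it, $u_j\le C\e_j^2$ on balls of radius $c\e_j$ centered on $\p\W_j$. Lemma \ref{lem:bar}(a),(b) at this scale traps $u_j$ between $(g_j-(1\pm o(1))d)_+$. Theorem \ref{thm:flat} at the scale $g_j$ gives the lower graph.

For (b), suppose that $u_j(p_j)=0$ with $p_j\in\W_j$ and $p_j'\to p'\in S$. For $y\in\p\W_j$ let
\[
m_j(y,\rho)=\frac1{\e_j\sqrt\rho}\sup_{\W_j\cap B_\rho(y)}|u_j-x_n| .
\]
We claim that there are $\eta,\theta\in(0,1)$ and $K$ such that, for large $j$,
\begin{equation}\label{eq:it}
m_j(y,\rho)\le\eta\ \Rightarrow\ m_j(y,\theta\rho)\le\eta\qquad\text{if } |y'-p'|\le1/K\text{ and } K\e_j^2\le\rho\le1/K .
\end{equation}
Consider a sequence of counterexamples with $K\to\infty$, and rescale by $\rho$. By the first part of the theorem, the limit is a minimizer of $\cJ$ with the constant weight $4\bar g(p')>0$. It is bounded by $\eta$, and it is nonnegative by \eqref{eq:lip}. By nondegeneracy for the thin one-phase problem \cite{CRS,DS1}, such a minimizer vanishes on $B'_{1/8}$ if $\eta$ is small in terms of $n$ and $\bar g(p')$. It is then at most $C\eta x_n$ near the origin. This is a contradiction if $C\theta<\sqrt\theta$.

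Near $p'$ we have $|\omega|\le Cx_n$. So $m_j(y,\rho_0)\le\eta$ for some fixed small $\rho_0$, all $y$ near $p'$, and large $j$. Iterating \eqref{eq:it} gives $|u_j-x_n|\le C\e_j(\e_j+\sqrt d)$ near $p'$. In particular $d(p_j)\le C\e_j^2$. Rescaling by $g_j(p_j')$, we obtain a global minimizer $v$ with datum $1$ that has a zero and satisfies $|v-x_n|\le C(1+\sqrt{x_n})$.

The function $x_n-v$ is harmonic and sublinear above a slab. So its supremum $L$ is finite and is approached in the slab, and $L>0$ because $v$ has a zero. Replacing $v$ by a limit of horizontal translates, we may assume that $L$ is attained. Then $(x_n-L)_+$ touches $v$ from below at a point of $\{x_n\ge L\}$. The strong maximum principle, or the Hopf lemma and the free boundary condition, gives $v=x_n-L$ on $\{x_n\ge L\}$. This contradicts Lemma \ref{lem:nodet}.
\end{proof}

\section{Optimal regularity}\label{sec:opt}

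In this section constants may depend on $\W,g,Q$. We say that $x_0\in\p\W$ is \emph{detached} if some rescaling $u_{x_0,r}$ satisfies the hypotheses of Lemma \ref{lem:bar}(b) with $\delta=1/2$. In that case $u(x_0+t\nu)=0$ for $t$ slightly larger than $2g(x_0)/Q(x_0)$. Set
\[
M(r)=\sup_{\W\cap B_r(x_0)}\big|u/Q(x_0)-\nu(x_0)\cdot(x-x_0)\big| .
\]

\begin{proposition}\label{prop:opt}
Suppose that $x_0$ is not detached, that $g(x_0)\le r_*^2$, and that $u$ has a zero in $\W\cap\bar B_{r_*}(x_0)$. Then $M(r_*)\le Cr_*^{3/2}$.
\end{proposition}

\subsection{Blowup}

Fix a radius $r_0$ at which $\p\W$ is a graph around each of its points. Let $r_k=2^{-k}r_0$, and consider only indices with $r_k\ge r_*$. Define
\[
A_0=r_0^{-3/2}M(r_0),\qquad A_k=\max\big\{r_k^{-3/2}M(r_k),\ 2^{-1/4}A_{k-1}\big\}.
\]
Then $A_k\le2^{3/2}A_{k-1}$, and $A_k\le Cr_k^{-1/2}$ by the Lipschitz bound. We call $k$ \emph{active} if $A_k=r_k^{-3/2}M(r_k)$. For an active $k$ we have $M(r_{k-i})\le2^{7i/4}M(r_k)$ for $0\le i\le k$.

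\begin{lemma}\label{lem:blow}
For every small $\eta>0$ there is $K\ge1$ with the following property. Let $k$ be active, with $A_k\ge K$ and $r_k\ge Kr_*$. Then $\e:=A_kr_k^{1/2}\le\eta$ and, for some $\xi$,
\begin{equation}\label{eq:close}
|u_{x_0,r_k}-(x_n-\e U_\xi)_+|\le\eta\e\quad\text{in }B_8 .
\end{equation}
Moreover $k+1$ is active and $A_{k+1}=(1+O(\eta))A_k$.
\end{lemma}

\begin{proof}
Consider a sequence of counterexamples with $K\to\infty$, so that $r_k\to0$. The functions $u_{x_0,r_k}$ subconverge to one of the minimizers in Lemma \ref{lem:zero}. The limit is not $0$ or $(x_n-L)_+$, because $x_0$ is not detached. It is not $\gamma x_n$ with $\gamma>1$, by Lemma \ref{lem:bar}(c) and since $r_*/r_k\to0$. So the limit is $x_n$, and $\e\to0$.

We have $r_k=o(\e^2)$. By \eqref{eq:scale} and Theorem \ref{thm:thin}, $u_{x_0,r_k}=(x_n-\e\omega)_++o(\e)$ locally uniformly, along a subsequence. Here $\omega$ solves the Signorini problem in $\R^n_+$, is $O(|x|^{7/4})$ at infinity, and has $\sup_{B_1^+}|\omega|=1$. If $\omega(0)>0$, then rescaling further by $c\e$ shows that $x_0$ is detached. If $\omega=-ax_n+o(|x|)$ with $a>0$, then Lemma \ref{lem:bar}(c) with $\mu=a\e$ shows that $u_{x_0,r_k}$ is positive in the part of its domain lying in a fixed small ball. Both are excluded, so \eqref{eq:sig} leaves only $\omega=U_\xi$. This proves \eqref{eq:close}.

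By \eqref{eq:close}, $M(r_{k+1})=(2^{-3/2}+O(\eta))M(r_k)$, which gives the last assertion.
\end{proof}

Take $K>A_0$, and consider a maximal interval of indices on which $A_k\ge K$ and $r_k\ge Kr_*$. At its first index $A_k$ has increased, so that index is active and $A_k\le3K$ there. By Lemma \ref{lem:blow}, the whole interval is active. If $\eta$ is small, it also follows that $A_k\le CKr_k^{-1/200}$ on the interval. Hence, for a small $\bar r$ depending on $K$,
\begin{equation}\label{eq:apriori}
A_k\le r_k^{-0.01}\quad\text{whenever }r_k\le\bar r .
\end{equation}
For $r_k\ge\bar r/2$ we have $A_k\le C\bar r^{-1/2}$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
A_{k_1}\le C(A_{k_0}+1)
\end{equation}
whenever $A_k\ge1$, $r_k\le\bar r$, \eqref{eq:apriori} and the conclusions of Lemma \ref{lem:blow} hold for $k_0\le k\le k_1$. We assume this from now on. We may decrease $\eta$ first and $\bar r$ afterwards.

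\subsection{The Weiss energy}

Fix $k\in[k_0,k_1]$, write $r=r_k$, $A=A_k$, $\e=Ar^{1/2}$, and set
\[
h=r^{0.4},\qquad\tau=\tau_k=r^{0.05}.
\]
On $\overline{B_1^+}$ define, with $T_\tau$ as in \eqref{eq:T},
\[
\widetilde W_k(x)=r^{-1/2}\big(x_n+h-u_{x_0,r}(x+he_n)\big),\qquad W_k=T_\tau(\widetilde W_k).
\]
Since $h\gg\e$, the function $\widetilde W_k$ is harmonic near $\overline{B_1^+}$. By \eqref{eq:close},
\begin{equation}\label{eq:WU}
|W_k-A_kU_\xi|\le C\eta A_k .
\end{equation}

\begin{lemma}\label{lem:prop}
If $\bar r$ is small, the following hold.
\begin{itemize}
\item[(a)] $W_k\ge0$ on $B_1'$, and $|\p_n\widetilde W_k|\le Cr^{0.07}$ on $B_1'\cap\{W_k>0\}$.
\item[(b)] On $B_1'$ we have $W_k=0$ where $x'\cdot\xi<-\eta'$ and $W_k>0$ where $x'\cdot\xi>\eta'$. Here $\eta'\to0$ as $\eta\to0$.
\item[(c)] For each fixed $i$ with $k+i\le k_1$, $|W_{k+i}(x)-2^{3i/2}W_k(2^{-i}x)|\le C_i\tau_k$.
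\end{itemize}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:grad}, Lemma \ref{lem:w} applies to $u_{x_0,2r}$ with $C\e$ in place of $\e$. Let $w$ be the corresponding function for $u_{x_0,r}$.

By \eqref{eq:lip}, $\widetilde W_k\ge-CAh\ge-\tau$ on $B_1'$, so $W_k\ge0$ there. If $W_k(y',0)>0$, then $w(y',h)>r^{0.55}$. Since $[w]_{C^{1/2}}\le Cr^{0.49}$, we get $w(\cdot,0)\ge r^{0.55}/2\gg\e^2$ on $B'_\rho(y')$ with $\rho=cr^{0.12}$. Lemma \ref{lem:w}(d) gives
\[
|\p_n\widetilde W_k(y',0)|\le CA\rho^{-1}h^{1/2}\le Cr^{0.07},
\]
which proves (a).

Near a point of $B_1'$ with $x'\cdot\xi<-\eta'$, the function $U_\xi$ is a negative multiple of $x_n$ to first order. So \eqref{eq:close} and Lemma \ref{lem:bar}(c) give $u_{x_0,r}\ge d$ near such a point, once $\eta$ and $r$ are small in terms of $\eta'$. Hence $\widetilde W_k\le Cr^{1/2}\le\tau$ at that point. The other half of (b) follows from \eqref{eq:WU}.

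In (c), the truncations contribute $O(\tau)$. The two different shifts contribute $O(Ah^{1/2})=O(\tau)$, by the H\"older bound on $w$.
\end{proof}

Let $\mathcal M=\{aU_\xi:\ a\ge0,\ |\xi|=1\}$, and let $P_k\in\mathcal M$ be closest to $W_k$ in $L^2(B_1^+)$. Define
\[
H_k=\int_{(\p B_1)^+}W_k^2,\qquad b_k=\int_{B_1^+}(W_k-P_k)^2,\qquad D_k=\int_{B_{1/2}^+}|D(W_k-P_k)|^2 .
\]
By \eqref{eq:WU}, $cA_k^2\le H_k\le CA_k^2$ and $b_k\le C\eta^2A_k^2$.

\begin{lemma}\label{lem:weiss}
For $k_0\le k<k_1$, and with constants independent of $\eta$,
\[
H_k-H_{k+1}\ge cD_k-Cb_k-Cr_k^{0.04}.
\]
\end{lemma}

\begin{proof}
We drop the index. Consider the Weiss energy
\[
\mathcal W_\rho(f)=\rho^{-n-1}\int_{B_\rho^+}|Df|^2-\frac32\rho^{-n-2}\int_{(\p B_\rho)^+}f^2 .
\]
We have $\Delta(W^2)=2|DW|^2$, and $|W\p_n\widetilde W|\le Cr^{0.06}$ on $B_1'$ by Lemma \ref{lem:prop}(a). So for $1/2\le\rho\le1$,
\[
\frac d{d\rho}\Big(\rho^{-n-2}\int_{(\p B_\rho)^+}W^2\Big)\ge\frac2\rho\,\mathcal W_\rho(W)-Cr^{0.06}.
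\]
The function $P$ is a $3/2$-homogeneous Signorini solution, and $W\ge0$ on $B_1'$. Integration by parts gives
\[
\mathcal W_\rho(W)=\mathcal W_\rho(W-P)-2\rho^{-n-1}\int_{B_\rho'}W\p_nP\ \ge\ \mathcal W_\rho(W-P).
\]
Now integrate over $\rho\in(1/2,1)$ and use Lemma \ref{lem:prop}(c).
\end{proof}

The next lemma shows that, summed over the scales, $b_k$ is much smaller than $D_k$.

\begin{lemma}\label{lem:three}
There is an integer $m=m(n)$ such that for every $\kappa>0$, if $\eta$ and $\bar r$ are small,
\[
b_{k+m}\le\tfrac14(b_k+b_{k+2m})+\kappa D_k+\tau_k\qquad\text{for }k_0\le k\le k_1-2m .
\]
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence with $\eta,\bar r\to0$. Rotate so that $P_k=aU$ with $U=U_{e_1}$, and let $\sigma=b_{k+m}^{1/2}$. Then $\tau_k=o(\sigma)$ and $\sigma=o(a)$. The functions $(W_k-P_k)/\sigma$ have $L^2(B_1^+)$ norm at most $2$ and are bounded in $H^1(B_{1/2}^+)$. Let $v$ be a weak limit in the latter space. It is also the $L^2$ limit of the harmonic functions $(\widetilde W_k-P_k)/\sigma$.

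By Lemma \ref{lem:prop}(a),(b), on $B'_{1/2}$ we have $v=0$ for $x_1<0$ and $\p_nv=0$ for $x_1>0$. The set $\{x_1=x_n=0\}$ has zero capacity, so $v$ is a finite energy solution of this mixed problem. Hence $v=\sum v_\lambda$, where $v_\lambda$ is a homogeneous solution of degree $\lambda\in\{\frac12,\frac32,\frac52,\dots\}$; see \cite{DS2}. Terms of different degrees are orthogonal on half spheres. The solutions of degree $3/2$ are spanned by $U$ and the functions $x_l\re(x_1+ix_n)^{1/2}$, $2\le l\le n-1$. They form the tangent space $\mathcal T$ to $\mathcal M$ at $U$. Therefore
\[
\phi(\rho):=\dist^2_{L^2(B_1^+)}\big(\rho^{-3/2}v(\rho\,\cdot),\mathcal T\big)=\sum_{\lambda\ne3/2}c_\lambda\rho^{2\lambda-3},\qquad c_\lambda\ge0 .
\]
Since $\sigma=o(a)$, the sets $(\mathcal M-P_k)/\sigma$ converge to $\mathcal T$. With $\theta=2^{-m}$, Lemma \ref{lem:prop}(c) gives $\phi(\theta)=1$ and $\phi(\theta^2)\le4$. Also $\phi(1/2)\le C(n)$. On the other hand, the series shows that
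\[
\phi(\theta)\le\theta^2\phi(\theta^2)+4\theta^2\phi(1/2).
\]
This is a contradiction for $m$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:opt}]
We sum Lemma \ref{lem:three} over $k$, and use $b_k\le C\eta^2A_k^2$ for the first and last $m$ indices. This gives
\[
\sum_{k=k_0}^{k_1}b_k\le2\kappa\sum_{k=k_0}^{k_1-1}D_k+C\eta^2(A_{k_0}^2+A_{k_1}^2)+C .
\]
Next we sum Lemma \ref{lem:weiss}, with $\kappa$ fixed so small that the terms $D_k$ can be dropped. We obtain
\[
cA_{k_1}^2\le H_{k_1}\le H_{k_0}+C\eta^2(A_{k_0}^2+A_{k_1}^2)+C .
\]
For small $\eta$ this is \eqref{eq:goal}. Hence $A_k\le C$ whenever $r_k\ge Kr_*$, and the proposition follows because $M$ is nondecreasing and bounded.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

All constants below are independent of $t_0$.

Let $g(x_0)=0$, and suppose that $x_0$ is not detached. Let $r_*$ be the distance from $x_0$ to $\W\setminus\W^+$, truncated at $r_0$. By Proposition \ref{prop:opt}, $M(r)\le Cr^{3/2}$ for $r>r_*$. If $r_*=0$, this is the expansion in (ii) with $\gamma=Q(x_0)$. If $r_*>0$, then $u$ is harmonic in $\W\cap B_{r_*}(x_0)$. The boundary $C^{1,1/2}$ estimate then gives the expansion, with $|\gamma-Q(x_0)|\le Cr_*^{1/2}$. Since $x_0$ is not detached, $\gamma\ne0$, and so $\gamma\ge Q(x_0)$ by Lemma \ref{lem:zero}. In particular $x_0\in\Lambda$ if $t_0$ is small.

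If instead $x_0$ is a detached zero of $g$, then Lemma \ref{lem:bar}(b) confines $\W^+$ to a film near $x_0$, and a neighborhood of $x_0$ is disjoint from $\Lambda$. This proves (ii) and (iii).

Next let $x_0\in\Lambda$ with $g_0:=g(x_0)<ct_0$, so that $x_0$ is not detached. We claim that
\begin{equation}\label{eq:M}
M(r)\le C\big(g_0+\sqrt{g_0r}+r^{3/2}\big)\qquad\text{for }r>\dist(x_0,\W\setminus\W^+).
\end{equation}
For $r\ge\rho:=\sqrt{g_0}$ this is Proposition \ref{prop:opt}. For $r<\rho$, Propositions \ref{prop:opt} and \ref{prop:grad} show that Lemma \ref{lem:w} applies to $u_{x_0,\rho}$ with $\e=C\sqrt\rho$. Since $x_0\in\Lambda$, part (c) of that lemma forces $|w(0)|\le C\e^2$. The H\"older bound on $w$ then gives $M(r)\le C\rho\,(\e^2+\e\sqrt{r/\rho})$, which is \eqref{eq:M}.

Finally let $x_0\in\p'\Lambda$. If $g_0\ge ct_0$, then (i) holds trivially, with a constant depending on $t_0$. Otherwise, zeros of $u$ in $\W$ accumulate at a point $p=x_0+t\nu(x_0)$ with $0\le t\le t_0$. Passing to the limit in \eqref{eq:M} from points of $\Lambda$, we find that its inequality holds at $x_0$ for all $r>t$. Evaluating at $p$ gives $t\le C(g_0+\sqrt{g_0t}+t^{3/2})$. So for small $t_0$,
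\begin{equation}\label{eq:zero}
t\le Cg_0 .
\end{equation}
Hence $M(r)\le Cg_0$ for $r\le t$, and (i) follows. \qed

\section{Folds in dimensions two and three}\label{sec:fold}

For $n\le3$ and $Q\equiv1$, the free boundary of a minimizer is smooth in the interior \cite{AC,CJK}.

\begin{proof}[Proof of Theorem \ref{thm:fold}]
Let $v$ be a global minimizer with datum $1$. Its blowdowns are among the functions in Lemma \ref{lem:zero}. If one of them is $(x_n-L)_+$, then $0$ is also a blowdown. If $0$ is a blowdown, then $v=(1-x_n)_+$ by Lemma \ref{lem:bar}(a),(b). If $\gamma x_n$ is a blowdown for some $\gamma>1$, then $v$ is positive by Lemma \ref{lem:bar}(c), and $v=1+\gamma x_n$. So we may assume that $v$ blows down to $x_n$. If $v$ is positive, then $v=1+x_n$, so we also assume that $v$ has a zero.

Lemma \ref{lem:bar}(a) and the Phragm\'en--Lindel\"of principle give $1-x_n\le v\le1+x_n$. Thus $|Dv|\le1$ on $\p\W^+$, and hence in $\W^+$.

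\smallskip
\emph{Step 1: growth.} Let $M(R)=\sup_{B_R^+}|v-x_n|$, so that $M(R)=o(R)$. We claim that
\[
M(R)\le\tfrac1{16}M(4R)+C\sqrt R\qquad\text{for }R\ge1 .
\]
If not, we apply Theorem \ref{thm:thin} along radii $R\to\infty$ at which this fails with $C\to\infty$, taking $\e=M(4R)/R$. We obtain a Signorini solution $\omega\not\equiv0$, which is nonnegative since $v\le1+x_n$. Its even extension is superharmonic, so $\omega(0)>0$. By Lemma \ref{lem:w}, the rescalings of $v$ by $cM(4R)$ then tend to $0$ in $B_1^+$. This contradicts the blowdown.

Iterating the claim gives $M(R)\le C\sqrt R$ for $R\ge1$. By Proposition \ref{prop:grad},
\begin{equation}\label{eq:Gglob}
|Dv-e_n|^2\le C/(1+x_n)\quad\text{in }\W^+ .
\end{equation}
Let $N=Dv$ be the inner normal on $F$. The function $w=x_n-v$ is harmonic in $\W^+$. The product $w\,\p_Nw=-\frac12x_n|Dv-e_n|^2$ is bounded on $F$, and $w\,\p_nw$ is bounded on $\{x_n=0\}$. Also $\mathcal H^{n-1}(F\cap B_R)\le CR^{n-1}$, because $\Delta v$ is the surface measure of $F$. Multiplying $\Delta w=0$ by $w$ times a squared cutoff, we obtain
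\begin{equation}\label{eq:energy}
\int_{\W^+\cap B_R}|Dv-e_n|^2\le CR^{n-1}\le CR^2\qquad\text{for }R\ge1 .
\end{equation}

\smallskip
\emph{Step 2: $\W^+$ is connected.} Let $\tilde v$ equal $0$ on the component of $\W^+$ that contains $\{0<x_n<1\}$, and equal $v$ elsewhere. Suppose that $\tilde v\not\equiv0$. As in Lemma \ref{lem:zero}, it blows down to a positive multiple of $x_n$, which must be $x_n$. Extended by zero, $\tilde v$ is a classical solution in $\R^n$. Theorem \ref{thm:flat} at large scales gives $\tilde v=(x_n-L)_+$, against Lemma \ref{lem:nodet}.

\smallskip
\emph{Step 3: $v$ is planar and monotone.} By \cite{CJK}, the quadratic form
\[
\mathcal Q(\phi)=\int_{\W^+}|D\phi|^2+\int_Fv_{NN}\,\phi^2
\]
is nonnegative on compactly supported Lipschitz functions that vanish on $\{x_n=0\}$. For $e\perp e_n$, the function $f=\p_ev$ is harmonic in $\W^+$, vanishes on $\{x_n=0\}$, and satisfies $\p_Nf=v_{NN}f$ on $F$. Hence $\mathcal Q(\eta f_+)=\int f_+^2|D\eta|^2$ for any cutoff $\eta$. By \eqref{eq:energy}, this tends to $0$ along logarithmic cutoffs. The Cauchy--Schwarz inequality for $\mathcal Q$ then shows that $f_+$ is harmonic in $\W^+$.

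By Step 2, $\p_ev$ is therefore positive, negative or identically zero in $\W^+$. If $n=3$, rotating $e$ to $-e$ produces a direction of invariance. So $v=v(x_1,x_n)$ after an isometry. It is not a function of $x_n$ alone, since it has a zero, is positive for large $x_n$, and $\W^+$ is connected. We may thus assume that $\p_1v>0$ in $\W^+$.

The set $\{v=0\}$ is connected. Indeed, it is the closure of its interior, and it is mapped into itself by translations in the direction $-e_1$. Take two interior points, at heights $t_1<t_2$. The limit of $v$ as $x_1\to-\infty$ is convex in $x_n$, so it vanishes near $[t_1,t_2]$. By nondegeneracy, $v=0$ on $\{x_1\}\times[t_1,t_2]$ for very negative $x_1$.

\smallskip
\emph{Step 4: $v=u_W$.} Let $z=x_1+ix_n$. The function $\Gamma=\p_nv+i\p_1v$ is holomorphic and maps $\W^+$ into the upper half disc. By the Hopf lemma, it maps $\{x_n=0\}$ into $(-1,1)$ and $F$ into the open upper half circle. So
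\[
\zeta=\log\frac{1+\Gamma}{1-\Gamma}
\]
satisfies $0<\im\zeta<\pi/2$ in $\W^+$, with $\im\zeta=0$ on $\{x_n=0\}$ and $\im\zeta=\pi/2$ on $F$.

On $F$ the function $(1-\Gamma)^2$ is a real multiple of $\Gamma$, and $dv=\im(\Gamma\,dz)$ vanishes along $F$. So the form $\im((1-\Gamma)^2dz)$, extended by zero, is closed in the half plane. Its primitive $\beta$ can be taken to vanish on $\{x_n=0\}$, and it equals a constant $2\pi c$ on $\{v=0\}$. By \eqref{eq:Gglob}, $|\beta|\le C\log(2+x_n)$. The Phragm\'en--Lindel\"of principle gives $\beta=4c\im\zeta$. This means that $(1-\Gamma)^2=4c\,\zeta'$, and so
\[
dz=c(1+e^\zeta)^2d\zeta,\qquad dv=c\im\big((e^{2\zeta}-1)\,d\zeta\big).
\]
The boundary values of $v$ force $c=2/\pi$, and we obtain \eqref{eq:W} up to a horizontal translation. The map $\zeta\mapsto z$ is injective on the closed strip, because its derivative has positive imaginary part off the real axis and is positive on it. Since $\p\W^+$ lies in the image of the boundary of the strip, $\W^+$ is the image of the whole open strip. This completes the classification.

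\smallskip
In (a), the Lipschitz bound gives $g(x_j)\le Cr_j$. The limit is therefore a global minimizer with a constant datum and with $e_n$ on its free boundary. Lemma \ref{lem:zero} and the classification identify it. In (b), the limit has datum $1$, has a zero by \eqref{eq:zero}, and blows down to $x_n$ by Theorem \ref{thm:main}(i). So it is $u_W$. The convergence of the free boundaries follows from Theorem \ref{thm:flat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
For a small $\rho>0$ let
\[
g(x)=\frac{x_3^2}{8\,(1+\rho^2-x_1)^{3/4}}\qquad\text{on }\p B_1 .
\]
Since $x_3^2\le(1-x_1)(1+x_1)$, we have $g\le(1+x_1)/4$, and hence $u\le(1+x_1)/4$. By Theorem \ref{thm:main}(ii),(iii), a neighborhood of $-e_1$ is disjoint from $\Lambda$.

Let $\eta$ be the constant of Lemma \ref{lem:bar}(c), and let $h$ be the harmonic replacement of $u$ in $\W\cap B_{2\rho}(e_1)$. We have $g\ge c\rho^{1/2}$ on a fixed portion of $\p\W\cap B_\rho(e_1)$. So $h\ge c\rho^{1/2}$ in
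\[
G=B_{3\rho/2}(e_1)\cap\{1-x_1>\eta\rho/4\}.
\]
Minimality and the Poincar\'e inequality give $\rho^{-3}\int(h-u)^2\le C\rho^2$. If $u$ had a zero in $G$, it would be at most $C\rho$ on a ball of radius $c\rho$ inside $G$, which is impossible for small $\rho$. Thus $u$ is harmonic in $G$, and $u\ge c\rho^{1/2}$ in $B_\rho(e_1)\cap\{1-x_1\ge\eta\rho/2\}$. Hence $u_{e_1,\rho}\ge2x_n-\eta$ in $B_1$. Lemma \ref{lem:bar}(c) with $\mu=1$ shows that $u$ is positive in $\W$ near $e_1$. By Theorem \ref{thm:main}(ii),(iii), a neighborhood of $e_1$ lies in $\Lambda$.

For small $s>0$, the circle $\p B_1\cap\{x_3=s\}$ therefore meets both $\Lambda$ and its complement. So it contains a point of $\p'\Lambda$, at which $0<g\le Cs^2$. This gives the sequence $x_j$. By Theorem \ref{thm:fold}(b), the normals of $F$ near $x_j$ approximate a whole half circle joining $\nu(x_j)$ to $-\nu(x_j)$. The last two assertions follow.
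\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} H. W. Alt, L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981).

\bibitem{AmC} L. Ambrosio, X. Cabr\'e, \emph{Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi}, J. Amer. Math. Soc. 13 (2000).

\bibitem{ACS} I. Athanasopoulos, L. A. Caffarelli, S. Salsa, \emph{The structure of the free boundary for lower dimensional obstacle problems}, Amer. J. Math. 130 (2008).

\bibitem{BCN} H. Berestycki, L. A. Caffarelli, L. Nirenberg, \emph{Further qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola Norm. Sup. Pisa 25 (1997).

\bibitem{CJK} L. A. Caffarelli, D. Jerison, C. E. Kenig, \emph{Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. 350 (2004).

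\bibitem{CRS} L. A. Caffarelli, J.-M. Roquejoffre, Y. Sire, \emph{Variational problems with free boundaries for the fractional Laplacian}, J. Eur. Math. Soc. 12 (2010).

\bibitem{CS} H. Chang-Lara, O. Savin, \emph{Boundary regularity for the free boundary in the one-phase problem}, arXiv:1709.03371.

\bibitem{DSV} G. De Philippis, L. Spolaor, B. Velichkov, \emph{(Quasi-)conformal methods in two-dimensional free boundary problems}, preprint (2021).

\bibitem{D} D. De Silva, \emph{Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. 13 (2011).

\bibitem{DS1} D. De Silva, O. Savin, \emph{Regularity of Lipschitz free boundaries for the thin one-phase problem}, J. Eur. Math. Soc. 17 (2015).

\bibitem{DS2} D. De Silva, O. Savin, \emph{$C^\infty$ regularity of certain thin free boundaries}, Indiana Univ. Math. J. 64 (2015).

\bibitem{FG} X. Fern\'andez-Real, F. Gruen, \emph{Continuity up to the boundary for minimizers of the one-phase Bernoulli problem}, arXiv:2408.10019.

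\bibitem{FSV} L. Ferreri, L. Spolaor, B. Velichkov, \emph{On the boundary branching set of the one-phase problem}, arXiv:2407.15230.

\bibitem{GP} N. Garofalo, A. Petrosyan, \emph{Some new monotonicity formulas and the singular set in the lower dimensional obstacle problem}, Invent. Math. 177 (2009).

\bibitem{G} A. Gurevich, \emph{Boundary regularity for free boundary problems}, Comm. Pure Appl. Math. 52 (1999).

\bibitem{HOW} S. D. Howison, J. R. Ockendon, S. K. Wilson, \emph{Incompressible water-entry problems at small deadrise angles}, J. Fluid Mech. 222 (1991).

\bibitem{JS} D. Jerison, O. Savin, \emph{Some remarks on stability of cones for the one-phase free boundary problem}, Geom. Funct. Anal. 25 (2015).

\bibitem{KKS} A. L. Karakhanyan, C. E. Kenig, H. Shahgholian, \emph{The behavior of the free boundary near the fixed boundary for a minimization problem}, Calc. Var. Partial Differential Equations 28 (2007).

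\bibitem{KS} A. L. Karakhanyan, H. Shahgholian, \emph{Analysis of a free boundary at contact points with Lipschitz data}, arXiv:1205.5052.

\bibitem{MS} D. Moreira, H. Shrivastava, \emph{Tangential contact between free and fixed boundaries for variational solutions to variable-coefficient Bernoulli-type free boundary problems}, Interfaces Free Bound. 26 (2024).

\bibitem{O} OpenAI, \emph{The critical dimension for one-phase Bernoulli minimizers}, preprint (2026).

\bibitem{S} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\bibitem{V} B. Velichkov, \emph{Regularity of the one-phase free boundaries}, Lecture Notes of the Unione Matematica Italiana 28, Springer, 2023.

\bibitem{Wa} H. Wagner, \emph{\"Uber Sto\ss- und Gleitvorg\"ange an der Oberfl\"ache von Fl\"ussigkeiten}, Z. Angew. Math. Mech. 12 (1932).

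\end{thebibliography}

\end{document}
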